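\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\GK}{\operatorname{GK}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\uExt}{\underline{\operatorname{Ext}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\qgr}{{\sf qgr}\,}

\begin{document}
\title{Artin's Conjecture for Normal Noncommutative Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

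\begin{abstract}
We prove Artin's conjectured birational classification for normal noncommutative projective surfaces over $\C$ whose modules have the dimension theory of the commutative case. The surfaces may be singular, and are not assumed to contain a commutative curve. The proof shows that they reduce modulo $p$ to maximal orders, and lifts a ruling of the center back to characteristic zero.
\end{abstract}
\maketitle

Unless we say otherwise, the ground field is $\C$ and modules are graded.

\section{Introduction}
A noncommutative projective surface is the category $\qgr A$ of a connected graded domain $A$ of Gelfand--Kirillov dimension three. Its function field $D$ is the degree zero part of the graded quotient ring of $A$. Duality theory, developed for graded algebras in \cite{dualizing}, \cite{yz} and for $\mathbb{Z}$-algebras in \cite{mn}, is meant to let one recognize such spaces from their homological properties. The central problem of this kind is due to Artin \cite[Conjecture 4.1]{artin}. He considered noetherian algebras with an Auslander dualizing complex whose dimension theory behaves as in commutative algebra. He conjectured that $D$ is then finite over its center, or a skew field $K(t;\sigma)$ or $K(t;\partial)$ over the function field $K$ of a curve, or the function field of a Sklyanin algebra.

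The analogous problem for curves was solved by Artin and Stafford \cite{as95}, \cite{as}. For surfaces there are detailed theories of regular algebras \cite{atv}, ruled surfaces and their blowups \cite{p1}, \cite{rains}, birationally commutative surfaces \cite{sierra}, orders in the Sklyanin algebra \cite{rss}, and maximal orders over commutative surfaces \cite{ci}. Chan and Nyman \cite{cn} construct a Mori contraction on a smooth surface containing a suitable rational curve. In each of these works a presentation, a curve, or the birational class is given in advance.

We prove the conjecture for normal surfaces (Theorem \ref{thm.main}). The hypotheses are in Definition \ref{def.surface}. We take Artin's condition on dimension to mean that the Krull, Gelfand--Kirillov and canonical dimensions agree and that Euler characteristics are polynomial. We also require $A$ to be strongly noetherian and normal. We do not assume smoothness, the existence of a normal element or of a proper two-sided ideal of infinite codimension, or anything about reduction modulo primes. We do not know whether the condition on Krull dimension is automatic, or whether finite normalizations always exist. In particular, the conjecture for an arbitrary domain of cubic growth remains open.

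The proof makes precise the idea behind the conjecture, that a noncommutative surface should deform an order of large index \cite{artin}. Reduction modulo $p$ has been used for known surfaces by Rains \cite{rains}, and Bell \cite{bell} proved that filtered deformations of two-dimensional commutative domains are PI in characteristic $p$. Our argument for the PI property is different. It uses modifications of curves at boundary points, which appear in \cite{sz} and \cite{rains}.

The paper is organized as follows. In Sections \ref{sec.surfaces} and \ref{sec.curves} we study points and curves, and find a curve that can be modified in two independent directions. In Section \ref{sec.reduction} we show that reduction modulo $p$ preserves all Hilbert functions. Section \ref{sec.ram} contains three facts about ramification. In Section \ref{sec.pi} we prove that the reductions are maximal orders finite over their centers, and in Section \ref{sec.anti} that their ramification is anticanonical. Finally, in Section \ref{sec.class}, we lift a ruling to characteristic zero and identify $D$.

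\section{Noncommutative surfaces}\label{sec.surfaces}
Let $A$ be a noetherian connected graded domain generated in degree one, with function field $D$. Modules are finitely generated right modules unless the context indicates otherwise, and all statements have left-hand versions. We write $H^i$ for cohomology in $\qgr A$, $\chi=\sum(-1)^ih^i$, and $\Gamma_*M=\bigoplus_nH^0(M(n))$.

\begin{definition}\label{def.surface}
We call $A$ a {\it normal surface} if $\GK A=3$ and
\begin{enumerate}
\item $A$ is strongly noetherian and has an Auslander balanced dualizing complex \cite{yz},
\item for every left or right module $M$, the Krull, Gelfand--Kirillov and canonical dimensions of $M$ agree, and $\chi(M(n))$ is a polynomial in $n$, and
\item every Veronese subalgebra $B=A^{(d)}$, $d\geq1$, is a maximal order whose graded primes $P$ with $\GK B/P=2$ are reflexive.
\end{enumerate}
\end{definition}

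These conditions pass to Veronese subalgebras, which have the same function field. {\it Until Theorem \ref{thm.main}, $A$ is a normal surface and $D$ is not finite over its center.} Thus $D$ is not PI. We write $\dim A_n=vn^2/2+O(n)$. We fix a countable algebraically closed field $k_0\subset\C$ with $A=A^\circ\otimes_{k_0}\C$.

A {\it point} (resp.\ {\it curve}) is an object of $\qgr A$ of GK-dimension one (resp.\ two). Its multiplicity $e(-)$ is the leading coefficient of its Hilbert polynomial. For a point $x$ we put $x_n=H^0(x(n))$, a space of dimension $e(x)$. A curve is {\it critical} if its proper quotients are points. Two critical curves are {\it commensurable} if they have a common nonzero subobject. We will use the following facts. The first three are standard consequences of local duality and the Auslander condition \cite{dualizing}, \cite{yz}.
\begin{enumerate}
\item[(D1)] $H^i(M)=0$ for $i\geq\GK M$.
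\item[(D2)] If $C$ is a critical curve then $\Gamma_*C$ is finitely generated, and $C^\vee=\bigoplus_nH^1(C(-n))^*$ is $\Gamma_*$ of a critical left curve. This is a duality.
\item[(D3)] The bimodule $\omega=H^3_{\mathfrak m}(A)^*$ is torsion-free, and $\uExt^1(T,\omega)=0$ if $\GK T\leq1$. As $A$ is a maximal order, $A=\End\omega$, so $\uExt^1(T,A)=0$ too. Hence, for homogeneous $a\ne0$, every nonzero submodule of $A/aA$ or $\omega/a\omega$ has GK-dimension two. If $C$ is a critical curve, a nonsplit extension of $\Gamma_*C$ by $\omega$ embeds $\Gamma_*C$ in a shift of some $\omega/a\omega$.
\item[(D4)] Every curve has a simple point as a quotient, since its Krull dimension as a module is two.
\end{enumerate}
A set of modules is {\it bounded} if its members have presentations of bounded size and degrees. By generic flatness \cite[Theorem 0.1]{asz}, the presentations of a given shape form finitely many locally closed families, each with constant Hilbert function.

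\begin{lemma}\label{lem.Im}
For each $m$ there is a nonzero graded ideal $I_m\subset A^\circ$ with the following property. For every field $k'\supset k_0$, it annihilates every graded $A^\circ\otimes k'$-module whose components have dimension at most $m$.
\end{lemma}
\begin{proof}
Otherwise, for each homogeneous $0\neq u\in A^\circ$ there is such a module $M^u$ with $M^u_0u\neq0$. By the Ore condition, some ultrafilter on these $u$ contains the homogeneous part of every nonzero $u'A^\circ$. The ultraproduct $M$ has components of dimension at most $m$, and $M_0u'\neq0$ for all $u'\neq 0$. So $M$ is not torsion over $A^\circ$. On its torsion-free quotient, nonzero homogeneous elements act bijectively in high degrees. Thus the function field of $A^\circ$ embeds in a matrix ring over a field, and $D$ is PI.
\end{proof}

A {\it boundary prime} is a graded prime $P$ with $\GK A/P=2$. We recall the description of $A/P$ from \cite{as}; the idealizers occurring there are excluded by the $\chi_1$ condition. There is a reduced projective curve $Y_P$, an order $\mathcal E$ in a product of matrix rings over the function fields of its components, and an ample invertible twisted bimodule $\mathcal B$, such that a Veronese subalgebra of $A/P$ equals $\bigoplus H^0(Y_P,\mathcal B^{\otimes n})$ in high degrees. Moreover, $\qgr A/P\simeq{\sf coh}\,\mathcal E$.

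So the simple points of $A/P$ have bounded multiplicity. Hence $P$ contains some $I_m$ and is defined over $k_0$. Conversely, every simple point of multiplicity at most $m$ is killed by one of the finitely many primes minimal over $I_m$. The corresponding modules $x_{\geq0}$ therefore form a constructible family.

We call a simple point {\it generic} if it is not defined over $k_0$. It then corresponds to a point of $Y_P(\C)\setminus Y_P(k_0)$ for a unique $P$. Two generic points are {\it independent} if they are algebraically independent over $k_0$, and {\it dependent} otherwise.

\begin{lemma}\label{lem.bpf}
After replacing $A$ by a Veronese subalgebra, for every simple point $x$ a general $b\in A_1$ induces a bijection $x_0\to x_1$.
\end{lemma}
\begin{proof}
We first note that a critical curve $C''$ receiving two linearly independent maps from a critical curve is not faithful. The nonzero combinations of the two maps are injective on $\Gamma_*$, and their cokernels have the same bounded Hilbert function. So $(\Gamma_*C'')I_m$ lies in all of the images, for some $m$. In degree $n$ the cokernels form a vector bundle on $\PP^1$ whose space of sections is $H^0(C''(n))$. Hence the images have zero intersection.

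Call $x$ a base point if the conclusion fails for it, and fix $0\neq b\in A_1$. Every base point is a quotient of $A/bA$, hence of one of its finitely many critical factors $C$. Suppose $C$ has infinitely many such quotients, and let $C_j$ be the kernel of the map onto $j$ of them. Since $\Ext^1(A/bA,x)\neq0$ for a base point $x$, we have $\dim\Ext^2(A/bA,C_j)\to\infty$. By (D1) this space is dual to the kernel of $b$ on a component of $C_j^\vee$. So, for large $j$, some critical factor of a shift of $A/Ab$ has two independent maps to $C_j^\vee$. Dualizing, we see that $C_j$ is not faithful. Hence $C$ is killed by a boundary prime.

Thus the base points have bounded multiplicity, and are killed by finitely many nonzero primes. By ampleness there is a $d$ such that $A_d\to\Hom_\C(x_0,x_d)$ is onto for all simple points killed by these primes. On any other simple point, $b^d$ is bijective for general $b$.
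\end{proof}

We make this replacement from now on.

\section{Curves}\label{sec.curves}
We say that a critical curve $C$ is {\it normalized} if $\Gamma_*C$ starts in degree zero.

\begin{lemma}\label{lem.bounded}
The modules $\Gamma_*C$, for $C$ a normalized critical curve of multiplicity $e$, form a bounded set. Every ultralimit of them is again of this form.
\end{lemma}
\begin{proof}
By (D4), $C^\vee$ embeds in a countable product of left points. So a very general $b\in A_1$ acts injectively on it, and $h^1(C(n))$ is nonincreasing. Hence $h^0(C(n))-en$ is nonincreasing, and $h^0(C(n))\leq e(n+1)$.

Let $C^i$ be a sequence of such modules. Identify $\C$ with an ultrapower of itself over $k_0$, and let $M$ be the degreewise ultraproduct of the $C^i$. A nonzero finitely generated submodule $M'\subset M$ specializes, for almost all $i$, to a module with the same Hilbert function and a nonzero map to $C^i$. So $M'$ is a curve of multiplicity exactly $e$. Therefore every such $M'$ is critical, and $\chi(M')\leq e$. If $\chi(M')$ is maximal then $M\subset\Gamma_*M'$, so $M$ is finitely generated.

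By (D3), $M$ embeds in a shift of some $\omega/a\omega$. Its specializations $M^i$ then embed in shifts of $\omega/a_i\omega$, so the maps $M^i\to C^i$ are injective. Choose $n_0$ such that $\dim M_n-en$ is constant for $n\geq n_0$. For almost all $i$ the map is bijective in degrees at most $n_0$, hence in all degrees by the first paragraph. This proves boundedness. The embedding $M\subset\Gamma_*M$ specializes in the same way, so it is an equality.
\end{proof}

\subsection{Completion along a boundary prime}\label{sec.completion}
Let $P$ be a boundary prime. By Definition \ref{def.surface}(3), the ideals $P^{-1}P$ and $PP^{-1}$ properly contain $P$. So $-\otimes_AP$ is an autoequivalence of $\qgr A$ modulo the points defined over $k_0$.

The homogeneous elements regular modulo $P$ form an Ore set in each $A^\circ/P^n$ \cite[Chapter 5]{kl}. Let $\widehat A_P$ be the graded inverse limit of the localizations. Its graded radical $J$ is invertible, $\widehat A_P/J$ is the graded quotient ring of $A^\circ/P$, and a general $z\in A_1^\circ$ is a unit. We apply Definition \ref{def.surface}(3) to a Veronese subalgebra in which $P$ splits completely. This shows that $(\widehat A_P)_0$ is a finite product of rings $M_r(V)$. Here $V$ is a complete noncommutative discrete valuation ring whose residue ring is the function field of a component of $Y_P$. So $J$ is generated by a normal element $t$ of degree zero. A nonzero homogeneous element $a$ is a unit of $\widehat A_P[t^{-1}]$, because $e(A/aA)$ is finite. The same construction can be made over $\C$.

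For a faithful critical curve $C$, let $\widehat C_P$ be the graded inverse limit of the modules $(C/CP^n)\otimes_{A^\circ}\widehat A_P$. This localization retains exactly the generic composition factors. The map $C\otimes P\to C$ is injective modulo points over $k_0$, so $t$ acts injectively on $\widehat C_P$. The successive layers of $\widehat C_P$ are translates of one another by the automorphism induced by $t$.

Consequently, each dependence class $\Theta$ of generic simple quotients of $C/CP$ gives a direct summand $\widehat C_\Theta$ of $\widehat C_P$, and $C$ embeds in it. Using $C\otimes P^{\pm1}$, we obtain critical curves $C(n\Theta)$, $n\in\mathbb Z$, commensurable with $C$. They have summand $\widehat C_\Theta t^{-n}$, and differ from $C$ only at translates of $\Theta$. We have $\chi(C(n\Theta))=\chi(C)+ne_\Theta$ for an integer $e_\Theta>0$.

\begin{proposition}\label{prop.two}
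Some faithful critical curve has two independent generic simple quotients.
\end{proposition}
\begin{proof}
Suppose not, and let $a\in A_d$ be generic over $k_0$. By Lemma \ref{lem.bpf}, $a$ is bijective on all simple points defined over $k_0$, and is regular modulo all boundary primes. As these primes are invertible modulo points, the critical factors of $A/aA$ are faithful. There are at most $dv$ of them.

Fix finitely many boundary primes. On a component of $Y_P$, the degree of $\det a$ is $d$ times the multiplicity of a critical curve supported there, so it is at least $d$. For $d$ large and divisible, ampleness shows that $A_d$ surjects onto the first order jets at any two general points of these curves. So the zeros of $\det a$ are simple and pairwise independent, and those on one component are conjugate over $k_0(a)$. Each is a simple quotient of $A/aA$. By our assumption, distinct zeros are quotients of distinct critical factors. Hence there are at most $v$ boundary primes, and we may assume that we have fixed all of them.

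Let $C$ be a critical quotient of $A/aA$. By (D4) it has a simple quotient, which is one of the zeros, say on $Y_P$. Every curve commensurable with $C$ has a generic quotient dependent on this zero. So $C$ has at least $d$ pairwise incommensurable conjugates over $k_0(a)$, and these are all quotients of $A/aA$. Therefore $e(C)\leq v$.

By Lemma \ref{lem.bounded}, $C$ is defined over a field of transcendence degree at most $\tau$ over $k_0$, where $\tau$ is independent of $d$. The closed set $\Sigma\subset\PP(A_d)$ of elements that are not injective on $H^0(C)$ is defined over this field and contains $a$. So it has codimension at most $\tau$. Choose a homogeneous $u\in P\cap A^\circ$ generating $J$, and take $d\geq\tau\deg u$. Every nonzero combination of the elements $u^iz^{d-i\deg u}$, $0\leq i\leq\tau$, is injective on the associated graded module of $\widehat C_P$, hence on $C$. This gives a $\PP^\tau$ disjoint from $\Sigma$, a contradiction.
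\end{proof}

\section{Reduction modulo $p$}\label{sec.reduction}
We fix a nonprincipal ultrafilter on the primes, and identify $\C$ with the ultraproduct of the fields $k_p=\overline{\mathbb F}_p$. From now on, ``almost all'', ``bounded'' and $o(1)$ refer to this ultrafilter, and $c,\epsilon$ denote positive constants independent of $p$.

Reducing finite presentations gives algebras $A_p$ and modules $M_p$, well defined for almost all $p$. Reduction is right exact. Conversely, every sequence of elements of bounded degree, or of presentations of bounded shape, is a reduction. The results of this section hold for any countable algebraically closed fields $k_p$ of characteristic $p$.

\begin{proposition}\label{prop.persist}
Let $M$ be a module.
\begin{enumerate}
\item For almost all $p$, $M_p$ has the same Hilbert function as $M$.
\item If $\GK M\leq2$, there is a $\mu$ such that the following holds for almost all $p$ and all $n,d$. Each nonzero subspace $W\subset(M_p)_n$ contains an $m\neq0$ with
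$$\dim mA_{p,d}\leq\dim WA_{p,d}-\dim W+\mu.$$
\end{enumerate}
\end{proposition}
\begin{proof}
The presentations are defined over a finitely generated ring. So, for almost all $p$, semicontinuity gives $\dim(M_p)_n\geq\dim M_n$ for all $n$.

Suppose $\GK M\leq2$ and $M$ lies in nonnegative degrees. Let $e$ be its multiplicity as a curve, possibly zero. By Lemma \ref{lem.bounded}, there is a constructible family $\mathcal S$ of such modules, of multiplicity at most $e$, which contains $M$ and all normalized critical curves of multiplicity at most $e$. By (D4), each member of $\mathcal S$ has a finite filtration with factors of the forms
$$\C(-j),\qquad x_{\geq j}\ \ (x\text{ a simple point}),\qquad C(-j)\ \ (C\in\mathcal S,\ j\geq1).$$
The members having such a filtration with given numerical data form a constructible set. Countably many of these sets cover $\mathcal S$, so finitely many do.

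Hence, for almost all $p$, every member of $\mathcal S_p$ has a filtration whose factors are quotients of modules of the same forms, and the Hilbert functions in characteristic zero add up correctly. The same is true of the family of modules $x_{\geq0}$, each of which is an extension of $x_0$ by $x_{\geq1}$. Since $j\geq1$ for the factors $C(-j)$, induction on the degree gives the opposite inequality for all members of these families at once.

This proves (1) when $\GK M\leq2$. For $M=A$ it follows by induction on the degree from the case of $A/zA$. Any module has a free submodule whose quotient has GK-dimension at most two, so (1) holds in general.

For (2), iterate the filtration of $M_p$ until all remaining factors $C(-j)$ have $j>n$. At every stage there are at most $e$ such factors, and their starting degrees increase. So only boundedly many factors $k_p(-n)$ arise. The other factors that are nonzero in degree $n$ are truncations of simple points of bounded multiplicity, and a general $b\in A_{p,1}$ is injective on them. Choose $m$ in the lowest step of the filtration that meets $W$. The graded piece of $W$ at that step has bounded dimension. The higher pieces contribute their full dimension to $WA_{p,d}/mA_{p,d}$, apart from the factors $k_p(-n)$.
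\end{proof}

\begin{corollary}\label{cor.exact}
Reduction is exact. In particular, the following hold for almost all $p$.
\begin{enumerate}
\item A given nonzero homogeneous element of $A$ has regular reduction.
\item If $I$ is an ideal of $A$, possibly $A$ itself, then $\uExt^i(M_p,I_p)=\uExt^i(M,I)_p$ in all degrees.
\item For fixed $n$, $h^1(A_p(n))$ is bounded.
\end{enumerate}
\end{corollary}
\begin{proof}
Exactness follows from right exactness and equality of dimensions, and implies (1). The modules in (2) are the cohomology of a complex of finitely generated left modules. By (2), $\uExt^i(k_p,A_p)$ lies in bounded degrees for $i\leq3$. So $H^1(A_p(n))=\uExt^2(A_p/(A_p)_{\geq j},A_p)_n$ for a bounded $j$.
\end{proof}

The description of $A/P$ and the construction of $\widehat A_P$ now carry over to $A_p/P_p$ and $\widehat A_{P,p}$. The conclusion of Lemma \ref{lem.Im} concerns finitely many degrees at a time, so it holds for $I_{m,p}$. In particular, a simple point of $A_p$ with bounded Hilbert function is the reduction of a simple point of $A$.

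\begin{lemma}\label{lem.pure}
Let $0\neq a\in A$ be homogeneous. There is an $\epsilon>0$ such that, for almost all $p$, every nonzero submodule $T\subset A_p/a_pA_p$ has $\liminf\dim T_n/n\geq\epsilon$.
\end{lemma}
\begin{proof}
Take $\mu$ from Proposition \ref{prop.persist}(2). It suffices to find $d$ such that $\dim mA_{p,d}>\mu$ for all homogeneous $m\neq0$, since then $\dim T_{n+d}>\dim T_n$ whenever $T_n\neq0$.

If there is no such $d$, there are $d_p\to\infty$ and $m_p\neq0$ with $\dim m_pA_{p,d_p}\leq\mu$. Proposition \ref{prop.persist}(2) gives $\dim m_pA_{p,j}\leq2\mu$ for $j\leq d_p$. The degreewise ultraproduct of the annihilators of the $m_p$ is then a right ideal $\mathfrak r$ with $\GK A/\mathfrak r\leq1$. It is finitely generated, so $m_p$ gives a nonzero element of $\uExt^1(A_p/\mathfrak r_p,A_p)$. This contradicts (D3) and Corollary \ref{cor.exact}.
\end{proof}

\section{Ramification of orders}\label{sec.ram}
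In this section, $Z$ is a normal projective surface over $k_p$, and $\Lambda$ is a reflexive order on $Z$ in a central simple algebra of degree $N$ and Brauer class $\alpha$. We put $\Delta_\Lambda=-2c_1(\Lambda)/N^2$ and $K_\Lambda=K_Z+\Delta_\Lambda$. For an ample Cartier divisor $H$, Riemann--Roch gives
\begin{equation}\label{eq.rr}
h^0(\Lambda(jH))=\tfrac12N^2(j^2H^2-jK_\Lambda\cdot H)+O(1).
\end{equation}
If $\Lambda$ is maximal, these divisors depend only on $\alpha$, and we write $\Delta_\alpha=\sum\Delta_EE$ and $K_\alpha$.

Let $e_E$ be the index of $\alpha$ over the completion at a prime divisor $E$, and let $r_E=N/e_E$. By Tsen's theorem, the residue ring of the local division algebra is the function field of a smooth curve $\widetilde E$. It is a simple extension of $k_p(E)$, so the residue degree and the ramification index both equal $e_E$. If $P_E$ is the prime of a maximal order over $E$, its different at $E$ is $P_E^{e_E\Delta_E}$. Powers of $P_E$ will always be taken to be reflexive.

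\begin{lemma}\label{lem.norm}
If $\alpha$ has index $n$, then $K_\alpha\cdot H\geq K_Z\cdot H/n$ for all nef $H$.
\end{lemma}
\begin{proof}
We may take $H$ ample and $\Lambda$ maximal in a division algebra. The reduced norm $H^0(\Lambda(jH))\to H^0(\cO(njH))$ is a homogeneous polynomial map with no nontrivial zeros. So its source has dimension at most that of its target. Now compare the linear terms, using (\ref{eq.rr}).
\end{proof}

The next result is a version of the adjunction formula of \cite{ci} which allows wild ramification.

\begin{lemma}\label{lem.adj}
If $Z$ is smooth, then $K_\alpha\cdot E\geq-(2+E^2)/e_E$.
\end{lemma}
\begin{proof}
Write $e=e_E$ and $G_i=P_E^i/P_E^{i+1}$. The sheaves $\cO_{\widetilde E}G_i$ and $G_{-i}\cO_{\widetilde E}$ are vector bundles of rank $r_E^2$ on $\widetilde E$. Multiplication and the trace pair them into $\cO_{\widetilde E}$, nondegenerately at the generic point. Hence $\chi(G_i)+\chi(G_{-i})\leq2r_E^2$. We sum over $0\leq i<e$, using $G_{i-e}=G_i(E)$, to obtain
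$$2\chi(\Lambda|_E)+N^2(1-1/e)E^2\leq2N^2/e.$$
Finally, $2\chi(\Lambda|_E)=-N^2(K_\alpha+E)\cdot E$.
\end{proof}

\begin{lemma}\label{lem.local}
Suppose $e=e_E>1$. Then one of the following holds.
\begin{enumerate}
\item (Tame case) $\Delta_E=1-1/e$, and conjugation by a uniformizer has order $e$ on $k_p(\widetilde E)$. Here we put $a_E=b_E=1$.
\item (Wild case) $p$ divides $e$ and $\Delta_E\geq1$. If $\Delta_E<p/4$, then $e=pm$ and $\Delta_E=a_E-b_E/e$, where $b_E=(a_E-1)m+1$ and the integer $a_E\geq2$ depends only on the $p$-primary part of $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over the completed strict henselization $\mathcal K$, a maximal order becomes a hereditary order with $m$ equal blocks over a division algebra $\mathcal D$ of degree $p^j$, where $e=mp^j$. Thus $\Delta_E=\Delta'+(m-1)/e$, where $\Delta'$ is the corresponding coefficient for $\mathcal D$. If $j=0$ we are in case (1). Otherwise the residue extension of $\mathcal D$ is purely inseparable, so $\Delta'\geq1$.

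Suppose $\Delta'<p/4$. Let $\pi$ be a uniformizer of $\mathcal K$ and $i=\lfloor\Delta'\rfloor$. Then $\pi^i$ is the reduced trace of an integral element. By Hensel's lemma, every element of $1+\pi^{2i+1}\cO_{\mathcal K'}$ is a reduced norm, over any henselian extension $\mathcal K'$ with uniformizer $\pi$. Its cup product with $\alpha$ therefore vanishes. This says that Kato's Swan conductor of $\alpha$ is at most $2i<p$ \cite[Section 2]{kato}. Multiplication by $p$ maps $\mathrm{fil}_n$ into $\mathrm{fil}_{\lfloor n/p\rfloor}$, and $\mathrm{fil}_0$ is the tame part \cite[Sections 3 and 6]{kato}. So $\mathcal D$ has period $p$. Period equals index over function fields of surfaces \cite{dejong}, \cite{lieblich}, hence over $\mathcal K$. Thus $j=1$.

Let $x\in\mathcal D$ lift a generator of the residue field, with minimal polynomial $f$, and let $t$ be a uniformizer. The ring $\gr\mathcal D$ is commutative. So $\operatorname{ad}x$ raises valuations by some $s\geq1$, with leading term a derivation $ut^{s+1}\partial_t$. Put $g(U)=f(x+U)/U$. Then $g(\operatorname{ad}x)$ maps $\mathcal D$ into $\mathcal K(x)$. By Euler's formula, the reduced trace of $y$ is the coefficient of $x^{p-1}$ in $g(\operatorname{ad}x)(y)$. Therefore, if $g(\operatorname{ad}x)$ raises valuations by exactly $w$, the different has valuation $w+p-1$.

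The roots of $g$ are eigenvalues of $\operatorname{ad}x$, so they have valuation at least $s$. Hence $w\geq s(p-1)$, which forces $s<p$. The coefficients of $g$ have valuations divisible by $p$. So the leading term of $g(\operatorname{ad}x)$ is $(ut^{s+1}\partial_t)^{p-1}$, which is nonzero on $t^s$. Thus $\Delta'=(s+1)(1-1/p)$, and we take $a_E=s+1$.
\end{proof}

\section{The reductions are maximal orders}\label{sec.pi}
By Proposition \ref{prop.two}, there is a faithful critical curve $C$ with independent classes $\Theta_1,\Theta_2$ of generic quotients. Let $P$ be the prime of $\Theta_1$. Passing to a Veronese subalgebra, we may assume that $(\widehat A_P)_0=M_r(V)$. We write $V_p$ for the corresponding ring in characteristic $p$.

\begin{proposition}\label{prop.pi}
For almost all $p$, the ring $V_p$ is PI.
\end{proposition}
\begin{proof}
The operation $\phi(C)=C(e_{\Theta_1}\Theta_2-e_{\Theta_2}\Theta_1)$ is invertible and preserves the Hilbert polynomial. By Lemma \ref{lem.bounded}, the marked curves $\phi^n(C,\Theta_1,\Theta_2)$ lie in a bounded family, and their ultralimits are critical. In an ultralimit, the points of $\Theta_1$ are still independent of those of $\Theta_2$ and of the other generic quotients on $Y_P$.

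Replace $C$ by an ultralimit whose field of moduli has maximal transcendence degree over $k_0$. Its translates under $\phi$ are ultralimits with the same transcendence degree. They are thus generic points of the finitely many top-dimensional components of the closed set of limits, and two of them are conjugate over $k_0$. Replacing $\phi$ by a power, we may assume that $\phi(C)$ is conjugate to $C$ as a marked curve.

The marked curves $C$ and $\phi(C)$, and the maps relating them, are defined over the function field of a $k_0$-variety. We reduce this variety modulo $p$, and let $k'$ be the algebraic closure of its function field. Independence of points and conjugacy persist for almost all $p$. So does exactness, by Corollary \ref{cor.exact} for the fields $k'$.

Let $T$ be the degree zero part of $\widehat C_{\Theta_1}$ for the reduced curve. It is a nonzero complete $M_r(V_p)\otimes k'$-module, $t$ acts injectively on it, and $\dim_{k'}T/Tt<\infty$. It is defined over a finitely generated subfield $k''\subset k'$. Finally, $T^\gamma\cong Tt^a$ for some $a>0$ and some automorphism $\gamma$ of $k'$ over $k_p$.

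Every automorphism of a curve over $\overline{\mathbb F}_p$ has finite order. So conjugation by a power of $t$ is trivial on $\gr V_p$, and therefore has $p$-power order on each $V_p/(t^m)$. Hence, for each $m$, there is an $n>0$ such that multiplication by $t^{an}$ gives an isomorphism $T/Tt^m\cong(T/Tt^m)^{\gamma^n}$.

The isomorphism class of $T/Tt^m$ is an orbit of a general linear group on tuples of matrices. Let $k_{(m)}\subset k''$ be the field of definition of the orbit closure. Then $\gamma^n$ fixes the class if and only if it fixes $k_{(m)}$ pointwise. As $k''$ is finitely generated, finitely many of the fields $k_{(m)}$ generate all of them. So a single $n$ works for all $m$. The relevant Hom spaces are finite-dimensional, so we obtain $T\cong Tt^{an}$.

This isomorphism is an endomorphism $f$ of $T$, and $T$ is free of finite rank over $k'[[f]]$. Every nonzero ideal of $V_p$ contains a power of $t$, so $V_p$ acts faithfully. Hence $V_p$ embeds in a matrix ring over $k'[[f]]$.
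\end{proof}

Let $\bar A$ be the image of $A_p$ in $\widehat A_{P,p}$. Its localizations are dense, so its nonzero graded ideals generate powers of $J$, and $\bar A$ is prime. It has finite GK-dimension and the ascending chain condition on annihilators, so it is Goldie \cite{is}. It has a graded quotient ring $S[z^{\pm1};\rho]$ \cite{gs}.

The $\bar A$-torsion in $\widehat A_{P,p}[t^{-1}]$ is a proper ideal, by density, and so is zero. Thus $S$ is a dense subring of $M_r(V_p[t^{-1}])$. By Proposition \ref{prop.pi}, it is a central simple algebra of some degree $N$ over a field $F$, and its index is at least $N/r$. Nonzero homogeneous elements of $A$ reduce to units of $S[z^{\pm1};\rho]$. So $D$ embeds in the ultraproduct of the rings $S$, and $N\to\infty$.

\begin{proposition}\label{prop.rho}
The algebra $\bar A$ is PI.
\end{proposition}
\begin{proof}
In this proof $p$ is fixed, and constants may depend on it. Let $w$ be the valuation of $V_p$, and $\kappa$ its residue field. Write $\gr_wF=\bar F[\tau^{\pm1}]$ with $\bar F\subset\kappa$.

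A power $\rho^m$ is trivial on $\kappa$, and then $\rho^m\tau=u\tau$ with $u\in\bar F$. Multiplying $z^m$ by a unit of $M_r(\kappa)$ gives an element $\zeta$ centralizing $M_r(\kappa)$. Essential left ideals of the prime PI ring $A_p/P_p$ contain central elements. So $\gr_w\bar A$ contains $x=\lambda\zeta^i$ and $y=\lambda'\zeta^i\tau$ for some $i>0$ and $\lambda,\lambda'\in\kappa^*$. These satisfy $xy=u^iyx$. If $u$ were not constant, the words of length $n$ in $x,y$ would span a space of dimension of order $n^3$. Thus $u$ is a root of unity, and we may assume that $\rho^m$ is trivial on $\gr_wF$. It follows that $\rho^{mp^j}f\to f$ for every $f\in F$.

For $f\in F$, put $\mathfrak r(f)=\{a\in\bar A: fa\in\bar A\}$ and
$$\hgt f=\limsup_n n^{-2}\sum_{i\leq n}\dim(\bar A/\mathfrak r(f))_i.$$
This is finite, since $\mathfrak r(f)$ contains a regular element. It is subadditive for differences and products. Since $\mathfrak r(\rho^nf)\supset z^n\mathfrak r(f)$, we have $\hgt\rho^nf\leq\hgt f+cn$. If $w(g)>0$ then $g\,\mathfrak r(g)\subset J^{w(g)}$, so $\hgt g\geq\epsilon w(g)$.

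We apply the last inequality to the $p^i$-th power of $g=\rho^nf-f$. If $g\neq0$, then
$$\epsilon p^iw(g)\leq2p^i\hgt f+cn.$$
Letting $i\to\infty$ bounds $w(g)$ independently of $n$. Hence $\rho^{mp^j}f=f$ for large $j$, and every element of $F$ has a finite orbit.

Choose an $F$-basis $\{s_i\}$ of $S$. Let $F'$ be generated by the orbits of the structure constants and of the coordinates of the $\rho(s_i)$ and of a basis of $\bar A_1z^{-1}$. Then $\bar A\subset(\bigoplus F's_i)[z^{\pm1};\rho]$, so $F'=F$. Thus $F$ is finitely generated and $\rho$ has finite order on it. By the Skolem--Noether theorem, $S[z^{\pm1};\rho]$ is finite over its center.
\end{proof}

Since $\bar A$ has a proper quotient of GK-dimension two, $\GK\bar A=3$ and $F$ has transcendence degree two. By the theory of trace rings \cite[13.9]{mr}, $\bar A$ lies in a graded maximal order $\Omega$, finite over an affine center, with which it shares a nonzero ideal.

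Let $Z$ be the normalization in $F$ of Proj of this center. Then $\Omega_n=H^0(Z,L_n)$ for reflexive sheaves $L_n\subset Sz^n$, and $\Lambda=L_0$ is an order in $S$. There is an ample $\mathbb Q$-divisor $H$ with $\rho$-invariant class such that $L_n\cong\Lambda(nH/N)$ for sufficiently divisible $n$. For these $n$,
\begin{equation}\label{eq.omega}
\dim\Omega_n=\tfrac12(H^2n^2-N(K_\Lambda\cdot H)n)+O(1).
\end{equation}
In particular, $H^2\leq v$.

\begin{proposition}\label{prop.vol}
For almost all $p$, we have $A_p=\bar A$, $H^2=v$ and $-K_Z\cdot H\leq c$.
\end{proposition}
\begin{proof}
Fix $n$. On a resolution of $Z$, let $D_n$ be the base point free divisor generated by the functions $\Nrd(uz^{-n})$, $u\in A_{p,n}$. Taking norms of products of general elements shows that $D_n\cdot H\leq nH^2$. By the Hodge index theorem, $D_n^2\leq n^2H^2$ and $D_n\cdot D_{n'}\leq2nn'v$.

There is an $n_0$, independent of $p$, such that $D_n$ is big for $n\geq n_0$. Indeed, for suitable $u$ of bounded degree, one of these functions has $w>0$ and another has nonconstant residue, and two such functions are algebraically independent. By the cone theorem, $K+3D_{n_0}$ is pseudo-effective. This gives $-K_Z\cdot H\leq c$, and $-K\cdot D_n\leq cn$ with $c$ independent of $n$.

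For almost all $p$ we have $D_n^2<p^2$, so a general member of $|D_n|$ is integral by Bertini's theorem. Riemann--Roch and Clifford's theorem on this curve give $h^0(D_n)\leq D_n^2/2+cn$. The norm has no nontrivial zero on $A_{p,n}$. Therefore
$$\dim A_n\leq H^2n^2/2+cn$$
for each fixed $n\geq n_0$ and almost all $p$. So $H^2\geq v-o(1)$.

Let $I=\ker(A_p\to\bar A)$. As $z$ is regular in both rings, $I/zI\subset A_p/zA_p$. If $I\neq0$, Lemma \ref{lem.pure} gives $H^2\leq v-\epsilon$, a contradiction.
\end{proof}

Thus $A_p$ is prime. Its image in the completion along any boundary prime has GK-dimension three, so $A_p$ embeds there too, together with its graded quotient ring.

\begin{theorem}\label{thm.order}
For almost all $p$, $A_p=\Omega$ and $\Lambda$ is a maximal order. Moreover, $NK_\Lambda\cdot H\leq c$, and $H\cdot\Gamma\geq\epsilon$ for every curve $\Gamma\subset Z$.
\end{theorem}
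\begin{proof}
Comparing (\ref{eq.omega}) with the Hilbert polynomial of $A$ gives $NK_\Lambda\cdot H\leq c$. Lemma \ref{lem.norm}, applied to a maximal order containing $\Lambda$, gives the opposite bound. So $B=\Omega/A_p$ satisfies $\dim B_n\leq cn$ for large and divisible $n$.

We will use Hopf's lemma: a bilinear map $U\times U'\to W$ of nonzero spaces without zero divisors has $\dim W\geq\dim U+\dim U'-1$.

Suppose $B'\subset B$ is a nonzero subbimodule. By (D3) and Corollary \ref{cor.exact}, $B'_n\neq0$ for large $n$. Choose $d$ with $\dim A_d>cd+2$. For some $n$ we have $B'_n\neq0$ and $\dim B'_{n+d}\leq\dim B'_n+cd+1$. So there are nonzero $m\in B'$ and $a_p\in A_{p,d}$ with $ma_p=0$. Then $A_pm$ embeds in a shift of $A_p/A_pa_p$. By Lemma \ref{lem.pure}, its nonzero submodules grow at least like $\epsilon n$.

Assume $B\neq0$, and take such an $m$. Since $A_p$ is affine PI, $A_pm$ has a uniform submodule $T$ that is torsion-free over $A_p/\mathfrak p$ for a graded prime $\mathfrak p$. Necessarily $\GK A_p/\mathfrak p=2$. The bimodule $TA_p$ has left Goldie rank at most $c/\epsilon$. By Tsen's theorem, the graded quotient ring of $A_p/\mathfrak p$ is a graded matrix ring over a skew Laurent ring over a field. Localizing $TA_p$ on the left therefore gives a right module whose components have dimension at most $j=\lceil c/\epsilon\rceil$ over that field.

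So $TI_{j,p}$ is a subbimodule of $B$ which is torsion over $A_p/\mathfrak p$. Its cyclic left submodules have GK-dimension at most one, and it vanishes by the paragraph before last. Now $I_j$ contains a product of nonzero graded primes. Hence there are a nonzero graded prime $P'$ of $A$ and an $f\in\Omega\setminus A_p$ with $fP'_p\subset A_p$. By (D3) and Corollary \ref{cor.exact}, $P'$ is a boundary prime.

The lattice $\widehat A_{P',p}\Omega$ is stable under right multiplication by $A_p$. By density it is a power of the radical, and so $\Omega\subset\widehat A_{P',p}$. It follows that $fP'_p\subset P'_p$. But $\End(P'_p)=A_p$, by maximality of $A$ and Corollary \ref{cor.exact}. This contradiction proves that $A_p=\Omega$. In particular, $L=L_1$ is an invertible bimodule and $\qgr A_p\simeq{\sf coh}\,\Lambda$.

A generically simple $\Lambda$-module on a curve $\Gamma$ has rank at most $N$, so its multiplicity is at most $H\cdot\Gamma$. If $H\cdot\Gamma<1$, Hopf's lemma shows that a translate of $\Gamma$ lies in the support of $A_p/a_pA_p$ for some $a_p\neq0$ of degree one. Lemma \ref{lem.pure} then shows that $H\cdot\Gamma$ cannot tend to zero.

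Finally, suppose $\Lambda$ is not maximal at $E$. Since $\Omega$ is a graded maximal order, $\Lambda$ is hereditary at $E$, with blocks of sizes $r_1,\dots,r_\ell$, where $\ell\geq2$ and $\sum r_i=r_E$. These sizes are the dimensions of the components of a general simple point $x$ on $E$. The coefficient of $E$ in $\Delta_\Lambda-\Delta_\alpha$ is $2\sum_{i<j}r_ir_j/(Nr_E)$. By the preceding bounds it is at most $c/N$. So all the $r_i$ but the largest are bounded. As $\dim x_{n+1}\leq\dim A_1\dim x_n$, the largest is bounded too. Hence the prime of $A_p$ over $E$ contains some $I_{j,p}$, and is the reduction of a boundary prime. But there $\Lambda$ is maximal, by Section \ref{sec.completion}.
\end{proof}

\section{The anticanonical divisor}\label{sec.anti}
Let $\alpha$ be the class of $S$. It is ramified along the divisor defined by $P_p$, with local index $N/r$. So Theorem \ref{thm.order} and Proposition \ref{prop.vol} give $-c\leq K_Z\cdot H\leq-\epsilon$. Let $\pi:X\to Z$ be the minimal resolution, which is therefore birationally ruled. From now on $K_\alpha$ and $\Delta_\alpha$ are formed on $X$, and we write $H$ for $\pi^*H$.

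For a numerical class $\xi$, put $\|\xi\|^2=(\xi\cdot H)^2/v-\xi^2\geq0$. We call $\xi$ {\it bounded} if $\xi\cdot H$ and $\|\xi\|$ are bounded.

\begin{lemma}\label{lem.ample}
The Picard number of $X$ and the class $K_X$ are bounded. There is a bounded ample class $H'=cH-G$, with $G$ effective and exceptional, such that $H'\cdot\Gamma\geq1$ for all curves $\Gamma$. For each bounded $\xi$, the classes $c'H'\pm\xi$ are nef for some bounded $c'$. Unless $X=\PP^2$, there is a ruling $f:X\to B$ whose fiber $\Phi$ has bounded degree.
\end{lemma}
\begin{proof}
By the cone theorem and Theorem \ref{thm.order}, $K_X+cH$ is nef for a bounded $c$. So $K_X^2\geq-c^2v$, which proves the first statement. Adjunction gives
$$\|\Gamma\|^2\leq(H\cdot\Gamma)^2/v+2+K_X\cdot\Gamma,$$
whence $\|\Gamma\|\leq c(1+H\cdot\Gamma)$. Thus the exceptional curves have a bounded intersection matrix, and we can choose a bounded $G$ with degree at most $-1$ on each of them. The same inequality gives the assertions about $H'$.

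Now run the minimal model program with scaling of $H'$. It ends with a Mori fiber space on whose fibers $H'+\lambda K_X$ is trivial, where $\lambda\leq H'\cdot H/(-K_X\cdot H)$. So the fibers, or the lines if the result is $\PP^2$, have $H'$-degree at most $3\lambda$. In the second case we use the lines through a point that was blown up.
\end{proof}

\begin{proposition}\label{prop.anti}
For almost all $p$, the divisor $Y=\sum_{e_E>1}a_EE$ is defined and has bounded degree, $K_X+Y\equiv0$, and the numbers $b_Er_E$ are bounded. If $X=\PP^2$, the same holds after blowing up a general point of $Y$.
\end{proposition}
\begin{proof}
We first check that $K_\alpha\cdot E\geq-1/p$ for each exceptional curve $E$. If $E^2\leq-2$, this follows from Lemma \ref{lem.adj}. If $E^2=-1$, then $K_X\cdot E\geq1$. So $K_\alpha\cdot E\geq0$ unless $\Delta_E>1$. In that case $p$ divides $e_E$, and Lemma \ref{lem.adj} applies again.

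Hence $K_\alpha\cdot H'\leq o(1)$. By Lemmas \ref{lem.norm} and \ref{lem.ample},
\begin{equation}\label{eq.small}
K_\alpha\cdot\xi=o(1)\quad\text{for every bounded class }\xi.
\end{equation}
In particular $\Delta_\alpha\cdot H'$ is bounded, so $\Delta_\alpha$ has boundedly many components and Lemma \ref{lem.local} applies to each. Write $\Delta_\alpha=\Delta'+\Delta''$, where $e_E\to\infty$ on $\Delta'$ and $e_E$ is bounded on $\Delta''$. Let $Y'=\sum_{E\subset\Delta'}a_EE$. Then $(Y'-\Delta')\cdot H'=o(1)$.

Form $\beta$ by multiplying the prime-to-$p$ part of $\alpha$ by the product of the bounded $e_E$, keeping the $p$-primary part. The index of $\beta$ tends to infinity, and $\Delta_\beta\leq Y'$. So $(K_X+Y')\cdot H'\geq-o(1)$ by Lemma \ref{lem.norm}. Comparing with (\ref{eq.small}), we find that $\Delta''=0$ and $Y'=Y$.

By (\ref{eq.small}), the bounded integral class $K_X+Y$ is now orthogonal to every bounded integral class. These include $K_X+Y$ itself and the image of $D_{n_0}$, which has positive square. So $K_X+Y\equiv0$ by the Hodge index theorem. Finally, Lemma \ref{lem.norm} gives
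$$\sum(b_E/e_E)E\cdot H'=-K_\alpha\cdot H'\leq c/N.$$

For the last statement we need only check that $K_\alpha\cdot E\geq-o(1)$ on the new exceptional curve $E$. If $p$ divides $e_E$, we use Lemma \ref{lem.adj}. Otherwise $\widetilde E\to E$ is a cyclic cover of degree prime to $p$, branched at most at the one point where $E$ meets the rest of $Y$. So it is trivial, and $K_\alpha\cdot E=-1+\Delta_{E'}$, where $E'$ is the component through the chosen point.
\end{proof}

If $X=\PP^2$ we make this blowup, so that $X$ has a ruling of bounded degree in all cases. The next argument is of the type introduced by Langton \cite{langton}. We write $\mathsf E$ for the exceptional locus of $\pi$.

\begin{lemma}\label{lem.rigid}
There is a maximal order $\tL$ on $X$, equal to $\Lambda$ away from $\mathsf E$, such that $H^1_{\mathsf E}(X,\tL\otimes\xi)=0$ for every numerically trivial line bundle $\xi$. In particular, $\pi_*\tL=\Lambda$.
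\end{lemma}
\begin{proof}
Choose any maximal order $\Lambda_0$ extending $\Lambda$. Consider the reflexive right $\Lambda_0$-lattices $I$ which equal $\Lambda$ away from $\mathsf E$. They satisfy
$$\chi(I)=\chi(\Lambda)-\operatorname{length}(\Lambda/\pi_*I)-\operatorname{length}R^1\pi_*I.$$
So $\chi(I)$ attains a maximum, and the lattices attaining it all contain one fixed lattice. Choose a minimal one $I$, and let $\tL=\mathcal End(I)$.

An element of $H^1_{\mathsf E}(\tL\otimes\xi)$ is a section of $(\tL(*\mathsf E)/\tL)\otimes\xi$. It defines a homomorphism $I\to(I(*\mathsf E)/I)\otimes\xi$. Write its kernel as $I_-$, which is reflexive, and its image as $(I_+/I)\otimes\xi$. Then $\chi(I_+^{**})\geq\chi(I_+)=2\chi(I)-\chi(I_-)$. Hence $\chi(I_-)\geq\chi(I)$, so $I_-=I$ and the section is zero.
\end{proof}

Let $\mathcal L_n=\tL\otimes_\Lambda L^n$, a left $\tL$-module with $H^0(\mathcal L_n)=A_{p,n}$.

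\begin{proposition}\label{prop.h1}
There is an $n_1>0$ such that, for every fixed multiple $n\geq0$ of $n_1$ and almost all $p$, the following hold. The module $\mathcal L_n$ is locally free of rank one, its reduced norm is numerically $nH$, and $h^1(X,\mathcal L_n)$ is bounded.
\end{proposition}
\begin{proof}
Let $y\in\pi(E)$ with $E\subset Y$. The reduced characteristic polynomial of an element of $\Lambda_y\cap P_E$ is a power of the variable at $y$. So this ideal lies in the radical, and the simple $\Lambda_y$-modules have dimension at most $r_E$. As $\pi(Y)$ is $\rho$-stable, they are points of $A_p$ with bounded Hilbert function. They are therefore reductions of simple points of $A$, and their Hilbert functions are constant.

A point $y\notin\pi(Y)$ is smooth or a rational double point, because $K_X\equiv-Y$. The class $\alpha$ is unramified near the fiber, so it splits over the completed local ring. There $\Lambda$ is the endomorphism ring of a reflexive module. At a smooth point there is one simple module, of dimension $N$. By \cite{av}, the total number of simple modules at the double points is at most twice the number of exceptional curves.

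Thus a bounded power of $L$ preserves the dimension of every simple module, and so is locally free. Also, $\rho$ has finite order on the N\'eron--Severi group of the minimal resolution, whose rank is bounded. So a bounded power of $\rho$ acts trivially there. This gives the first two assertions.

By Corollary \ref{cor.exact}(3), it remains to bound the length of $T=R^1\pi_*\tL$. Put $\xi=\cO(K_X+Y)$ and $\mathcal I=\bigcap P_E^{b_E}$. By Lemma \ref{lem.local}, $\mathcal Hom(\tL,\omega_X)=\mathcal I\otimes\xi$. By formal duality and Lemma \ref{lem.rigid}, the dual of $T$ is
$$H^1_{\mathsf E}(\mathcal I\otimes\xi)=H^0_{\mathsf E}((\tL/\mathcal I)\otimes\xi).$$
So $T$ is killed by $\mathfrak a=\pi_*\bigcap_{E\subset\mathsf E\cap Y}P_E^{b_E}$. Lemma \ref{lem.rigid} also shows that $T$ embeds in the second local cohomology of $\Lambda$. Hence $T\subset\mathcal Ext^2_\Lambda(\Lambda/\mathfrak a,\Lambda)$.

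The finite-dimensional algebra $\Lambda/\mathfrak a$ embeds in an artinian ring of length at most $\sum b_Er_E$. So it has bounded Loewy length and boundedly many simple modules. These are reductions of simple points of $A$. By Corollary \ref{cor.exact}, the spaces $\Ext^1(x,x')$ and $\mathcal Ext^2_\Lambda(x,\Lambda)$ have bounded dimension for such points $x,x'$. The first bound shows that $\Lambda/\mathfrak a$ has bounded length, and the second then bounds the length of $T$.
\end{proof}

\section{Birational classification}\label{sec.class}
We regard $D$ as a subring of the ultraproduct of the algebras $S$, and similarly for the graded quotient rings. We call a homogeneous element of the latter ultraproduct {\it bounded} if it lies in the graded quotient ring of $A$. This holds if and only if its product with some nonzero homogeneous element of $A$, on either side, lies in $A$. A nonzero bounded element is invertible.

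Let $f:X\to B$ be our ruling, and $h=H\cdot\Phi$. Let $\mathcal R=f_*\tL$, and let $\mathcal A$ be the restriction of $\tL$ to the generic fiber. Below, $n$ denotes a multiple of $2n_1$. By Proposition \ref{prop.h1}, $h^1(B,f_*\mathcal L_n)$ is bounded for fixed $n$.

\begin{proposition}\label{prop.field}
For almost all $p$, $S$ is a division algebra, $R_0=H^0(\mathcal A)$ is a field of degree $N$ over $k_p(B)$, and $H^1(\mathcal A)=0$. Every horizontal component $E$ of $Y$ has $e_E=N$.
\end{proposition}
\begin{proof}
We have $Y\cdot\Phi=2$ and $b_E\geq a_E$. Therefore
\begin{equation}\label{eq.fiber}
-NK_\alpha\cdot\Phi=\sum b_Er_E\,E\cdot\Phi\geq2.
\end{equation}
The dualizing bimodule of $\mathcal A$ is thus a proper invertible ideal. By Serre duality, $\Ext^1(\mathcal E,\mathcal E')=0$ for stable right $\mathcal A$-modules whose slopes satisfy $\mu(\mathcal E')\geq\mu(\mathcal E)$. So $\mathcal A$ is a direct sum of at most $r$ stable modules. For such a pair, Riemann--Roch and (\ref{eq.fiber}) give $\dim_{k_p(B)}\Hom(\mathcal E,\mathcal E')\geq N/r^2$.

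Let $\mathcal E$ be a summand of minimal slope. By Tsen's theorem, $\End\mathcal E$ is the function field $R'$ of a smooth curve $B'$ over $B$. The $R'$-space $\Hom(\mathcal A,\mathcal E)$ has dimension at most $r$. It is the generic fiber of a vector bundle $\mathcal V$ on $B'$ that is stable under $\mathcal R$. After twisting, we may assume $0<h^0(\mathcal V)\leq r$. A nonzero section is a split surjection $q:\mathcal A\to\mathcal E$. The kernel $\mathfrak r$ of the map $\mathcal R\to\mathcal V$, $u\mapsto qu$, has $h^1(\mathfrak r)\leq h^1(\mathcal R)+r$.

Suppose $\ker q\neq0$, and choose a nonzero map $\varphi:\mathcal E\to\ker q$. Take a bounded $j>h^1(\mathfrak r)$ and general points $y_1,\dots,y_j\in B'$. Let $u_i$ be a uniformizer at $y_i$ which is a unit at the other points of the same fiber. Some nontrivial combination of the principal parts $\varphi u_i^{-1}q$ is realized by a rational section $x$ of $\mathfrak r$ with no other poles. Since $qx=0$, the element $x$ is a nonzero zero divisor.

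For $u\in A_{p,n}$, we have $xu\in A_{p,n}$ as soon as $qu$ vanishes at each $y_i$. The $R'$-dimension of $H^0(\mathcal E\otimes\mathcal L_n)$ is at most $r+r^2nh$, so these are $O(n)$ linear conditions. As $\dim A_n$ is quadratic, they have a nonzero solution for a bounded $n$. Thus $x$ is bounded, a contradiction.

So $\mathcal A$ is stable, $R_0$ is a field, and $H^1(\mathcal A)=0$. By Riemann--Roch,
$$[R_0:k_p(B)]=\tfrac12N\sum b_Er_E\,E\cdot\Phi.$$
This degree is at most $N$, because $R_0\otimes_{k_p(B)}F$ is a subfield of $S$. Hence equality holds in (\ref{eq.fiber}), and $r_E=1$ for each horizontal $E$.
\end{proof}

Let $B'$ be the smooth projective curve with function field $R_0$.

\begin{lemma}\label{lem.lift}
Let $\mathcal F\subset(f_*\mathcal L_n)^{\oplus\ell}$ be a left $\mathcal R$-submodule, where $n$, $\ell$ and $h^1(\mathcal F)$ are bounded. Then its generic fiber is spanned over $R_0$ by vectors with bounded entries. Moreover, $R_0$ contains a nonconstant bounded element.
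\end{lemma}
\begin{proof}
The generic fiber has bounded dimension. Suppose $y$ lies outside the span of the bounded vectors. Choose a bounded $j>h^1(\mathcal F)$, and general points of $B'$ with uniformizers $u_1,\dots,u_j$ as above. Some nontrivial combination of the principal parts $u_i^{-1}y$ is realized by a rational section $x$ with no other poles. Its poles show that $x$ also lies outside the span.

For $u\in A_{p,n'}$, the entries of $ux$ lie in $A_p$ if $u$ vanishes at the chosen points. These are $O(n')$ conditions, so $x$ is bounded, a contradiction. The same construction with $\mathcal F=\mathcal R$ and $y=1$ proves the last statement.
\end{proof}

Fix a horizontal component $E$ of $Y$, and let $\delta=E\cdot\Phi\in\{1,2\}$. Let $w$ be the valuation of $S$ at $E$. Put $R_i=H^0(P_E^{-i}\mathcal A)$ for $i\geq0$, and let $\mathbf R_i$ be the intersection of $D$ with the ultraproduct of the $R_i$. We write $K=\mathbf R_0$ and $\mathbf R=\bigcup\mathbf R_i$.

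\begin{proposition}\label{prop.R}
The field $K$ is the function field of a complex curve. Each $\mathbf R_i$ has dimension $1+\delta i$ over $K$ on either side, and $D$ is the quotient division ring of $\mathbf R$. If $\delta=2$, conjugation by a uniformizer has infinite order on the residue field of $w$ on $D$.
\end{proposition}
\begin{proof}
Let $x=uu'^{-1}\in K$ be nonconstant, with $u,u'\in A_n$. For general $\lambda$, the divisor of zeros of $\Nrd(x-\lambda)$ consists of $\deg x$ fibers, where the degree is taken on $B'$. Its $H$-degree is at most $nv$, so $\deg x$ is bounded. Any other element of $K$ then satisfies, together with $x$, an equation of bounded bidegree. So it has degree at most $\deg x$ over $\C(x)$. Hence $K$ is finite over $\C(x)$.

Next, suppose that elements of $D$ are left linearly dependent over the ultraproduct of the $R_0$. Clearing denominators, we may assume they lie in $A_n$. They define a map $\mathcal R^{\oplus\ell}\to f_*\mathcal L_n$ whose kernel has $h^1\leq\ell h^1(\mathcal R)+\dim A_n$. By Lemma \ref{lem.lift}, they are dependent over $K$.

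Since $H^1(\mathcal A)=0$, we have $\dim_{R_0}R_i=1+\delta i$. Put $m=nh/\delta$, and let $\mathcal F_i=f_*(P_E^{m-i}\mathcal L_n)$ for $0\leq i\leq m$. The reduced norm maps $H^0(P_E^j\mathcal L_n/P_E^{j+1}\mathcal L_n)$, without nontrivial zeros, to the sections of a line bundle on $E$ of degree $(nH-jE)\cdot E$. So these spaces have bounded dimension for $j\leq m$, and $h^1(\mathcal F_i)$ is bounded.

On the generic fiber, $P_E^m\mathcal L_n$ has the same rank and degree as $\mathcal A$. It therefore has a nonzero section $u_0$, which generates it. By Lemma \ref{lem.lift} we may take $u_0$ bounded. The generic fiber of $\mathcal F_i$ is $R_iu_0$, so the same lemma shows that $R_i$ is spanned by bounded elements. As $n$ is arbitrary, this and the previous paragraph give the left dimension of $\mathbf R_i$ for all $i$. The right dimension follows by symmetry. Also $A_nu_0^{-1}\subset\mathbf R_m$, so $\mathbf R$ has quotient division ring $D$.

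If $\delta=2$, then $a_E=1$ and $E$ is tame. Conjugation by a uniformizer has order $N$ on $k_p(\widetilde E)$. If its $j$-th power fixed the residue of $x$, which has degree $2\deg x$ on $\widetilde E$, we would have $N\leq2j\deg x$. This is impossible for bounded $j$.
\end{proof}

The dihedral structure in the next lemma is the one underlying Rains' construction of ruled surfaces \cite[Section 2]{rains}.

\begin{lemma}\label{lem.dihedral}
Suppose $\delta=2$. There is a function field $L$ of a curve, with an automorphism $\sigma$ of infinite order, such that $D=L(t;\sigma)$ or $D=L(t;\sigma)^\theta$. In the second case, $\theta(t)=t^{-1}$, and $\theta$ acts on $L$ by an involution $\iota$ with $\iota\sigma\iota=\sigma^{-1}$.
\end{lemma}
\begin{proof}
The ring $\gr\mathbf R$ is a domain whose components of positive degree are two-dimensional over $K$ on either side. So it equals $K\oplus\bigoplus_{i>0}Lt^i$, where the residue field $L$ is a quadratic extension of $K$. Let $\iota$ be its involution. Conjugation by $t$ is an automorphism $\sigma$ of $L$, of infinite order by Proposition \ref{prop.R}.

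As $K\otimes_\C K$-modules, $Lt^i$ and $Lt^j$ have disjoint supports unless $\sigma^j\in\langle\iota\rangle\sigma^i\langle\iota\rangle$. This forces $j=i$, or else $j=-i$ and $\iota\sigma^i\iota=\sigma^{-i}$. It follows that the centralizer of $K$ in the completed valuation ring maps isomorphically onto $L$. Splitting the $L$-bimodule filtration identifies the completion of $D$ with $L((t^{-1};\sigma))$. It also follows that $\mathbf R=K\oplus\bigoplus_{i>0}U_i$, for $K$-bimodules $U_i\subset Lt^i+Lt^{-i}$ projecting isomorphically onto $Lt^i$.

If $U_1=Lt$, then $D=L(t;\sigma)$. Otherwise $\iota\sigma\iota=\sigma^{-1}$, so $\sigma(K)\neq K$ and $K\sigma(K)=L$. The bimodule structure then gives
$$U_1=\{\lambda t+s\,\iota(\lambda)t^{-1}:\lambda\in L\}$$
for some $s\in L^*$. The constant term of $(\lambda t+s\iota(\lambda)t^{-1})(t+st^{-1})$ is $\lambda\sigma(s)+s\iota(\lambda)$. It lies in $K$ for all $\lambda$, so $s$ is fixed by the involution $\iota\sigma$.

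Hence $\theta|_L=\iota$ and $\theta(t)=st^{-1}$ define an involution of $L[t^{\pm1};\sigma]$. By counting dimensions, its fixed ring is $\mathbf R$. Rescaling $t$ changes $s$ by an arbitrary norm for $\iota\sigma$. By Tsen's theorem, we can therefore arrange that $s=1$.
\end{proof}

We now drop the standing assumption on $D$.

\begin{theorem}\label{thm.main}
Let $A$ be a normal surface over $\C$, in the sense of Definition \ref{def.surface}. Then its function field $D$ is one of the following:
\begin{enumerate}
\item a division algebra finite over its center,
\item $K(t;\sigma)$ or $K(t;\partial)$, where $K$ is the function field of a curve, $\sigma$ is an automorphism and $\partial$ is a derivation, or
\item the fixed ring of $\C(E)(t;\sigma)$ under the involution given by inversion on $E$ and $t\mapsto t^{-1}$, where $E$ is an elliptic curve and $\sigma$ is a translation of infinite order.
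\end{enumerate}
\end{theorem}
\begin{proof}
Suppose (1) fails, so that Proposition \ref{prop.R} applies. If $\delta=1$, choose $y\in\mathbf R_1\setminus K$. Then $\mathbf R_1=K+Ky=K+yK$, and $\mathbf R$ is an Ore extension $K[y;\sigma,\partial]$. If $\sigma\neq1$, the $\sigma$-derivation $\partial$ is inner. So (2) holds.

If $\delta=2$, we use Lemma \ref{lem.dihedral}, and need only consider $D=L(t;\sigma)^\theta$. As $\sigma$ has infinite order, $L$ has genus at most one. In genus one, $\sigma$ is a translation and $\iota$ is an inversion, which is (3).

In genus zero we can write $L=\C(x)$ with either $\sigma x=qx$ and $\iota x=x^{-1}$, or $\sigma x=x+1$ and $\iota x=-x$. In the first case the fixed ring is again isomorphic to $\C(x)(t;\sigma)$ \cite[Section 13.6]{sv}, \cite{fryer}. In the second case $x=-t\partial_t$, and the fixed ring is the division ring of differential operators over $\C(t+t^{-1})$. Both are of type (2).
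\end{proof}

The division rings in (3) are the Sklyanin function fields, in the description due to Van den Bergh which is recorded in \cite{artin}. Thus the list in Theorem \ref{thm.main} is the one conjectured by Artin.

\end{document}
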